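# Incipient Spanning Clusters in Square Bond Percolation: Exact Finite Size Corrections for Any Number of Clusters

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the decay rate of the probability that $k$ clusters span a long strip or cylinder of width $L$ in critical bond percolation on the square lattice. The result is rigorous and uniform in $1\le k\le L$. It gives Cardy's exponents together with their corrections of orders $1/L$, $\ln L/L^2$ and $1/L^2$, all in closed form. On the cylinder, Cardy's value is accurate up to $o(1)$ if and only if $k^4\ln L=o(L^2)$. We also prove Aizenman's lower bound on every finite cylinder, for $k\ge2$, with the optimal constant $2\pi/3$.

## 1. Introduction

Several large clusters can cross a critical sample at once. Aizenman [1] proved that $k$ of them span a rectangle of aspect ratio $r$ with probability between $Ae^{-\alpha k^2r}$ and $e^{-\alpha'k^2r}$. Cardy [2] predicted the exact exponents $\epsilon_k$. Shchur [3] confirmed them numerically for $k\le3$ in square site percolation. He fitted the dependence on the width by $A/(L+L_0)$ for free boundaries and by $c/L^2$ for periodic ones.

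Three later developments concern this problem. The first is the scaling limit at fixed $k$. The exponents were proved on the triangular lattice [4], and a recent preprint obtains conformal invariance for square bond percolation [5].

The second is the rigorous Bethe ansatz for the homogeneous six-vertex model. Kozlowski [6] obtained expansions in the regime corresponding to $k$ proportional to $L$. The leading $k^2$ law was obtained for $\sqrt L\ll k\ll L$ in [7].

The third concerns corrections to scaling. Feng, Deng and Blöte [8] found numerical evidence of a term $\ln L/L^2$ for $k=1$. Lukyanov [9, Eq. (3.6)] had derived such a logarithm, by non-rigorous perturbation theory, for the low-temperature free energy of the related XXZ chain. His expression has the same structure as (2) below, including the digamma function and the number $11/12$.

Here we prove a formula for the lattice exponents that covers both boundary conditions and all $k\le L$ at once. Section 2 states the results. Sections 3 and 4 reduce them to an exact identity for the Bethe roots. Section 5 analyses the extreme roots, and Section 6 completes the proof. Sections 7 and 8 treat the consequences for free and periodic boundaries.

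## 2. Exponents of incipient spanning clusters

Take rows $0,\dots,M$ of $L\ge3$ sites, with free (FBC) or periodic (PBC) transverse boundary conditions. Each bond is open with probability $1/2$. We omit the transverse bonds of row $M$; this makes the cylinder self-dual and does not affect decay rates. Let $P(k,r;L)$, $r=M/L$, be the probability that at least $k$ distinct open clusters join row $0$ to row $M$, and put

$$\epsilon_k(L)=\lim_{r\to\infty}r^{-1}\ln P(k,r;L).\tag{1}$$

Table 1 defines parameters $\nu,\ell,\Psi$ and a rescaled exponent $X$. Here $\psi=\Gamma'/\Gamma$.

**Table 1.** Parameters of the three cases.

| Case | $\nu$ | $\ell$ | $\Psi$ | $\epsilon_k(L)$ | Cardy's $\epsilon_k$ |
|---|---|---|---|---|---|
| FBC, $k\ge1$ | $2k-\frac12$ | $2L+\frac1{\sqrt2}$ | $\psi(2k)$ | $-\frac{\pi L}{\ell}X$ | $-\frac{2\pi}3k(k-\frac12)$ |
| PBC, $k\ge2$ | $k$ | $L$ | $\psi(k+\frac12)$ | $-2\pi X$ | $-\frac{2\pi}3(k^2-\frac14)$ |
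| PBC, $k=1$ | $\frac34$ | $L$ | $\frac12[\psi(\frac54)+\psi(-\frac14)]$ | $-2\pi X$ | $-\frac{5\pi}{24}$ |

**Theorem 1.** *Let $x=(\nu^2-\frac14)/3$. For all $1\le k\le L$,*

$$X=x-\frac{x^2}{2\ell^2}\Big[\ln(12\sqrt2\,\ell)+\frac{11}{12}-\Psi\Big]+\frac{5x}{12\,\ell^2}+O\Big(\frac{k^4}{L^2}\Big(\frac kL\Big)^{1/13}\Big),\tag{2}$$

*with an absolute implied constant.*

In particular, $\epsilon_k(L)/k^2\to-2\pi/3$ in both geometries whenever $k\to\infty$ and $k/L\to0$.

**Theorem 2.** *Consider PBC.*

*(a) For all $2\le k\le L$ and all $r$, $P(k,r;L)\ge\exp(-\frac{2\pi}3k^2r)$. The constant $2\pi/3$ cannot be lowered.*

*(b) Let $L\to\infty$ and $1\le k=k(L)\le L$. Then $\epsilon_k(L)-\epsilon_k\to0$ if and only if $k^4\ln L/L^2\to0$.*

Below, $C$ denotes absolute constants.

## 3. Transfer matrix

### 3.1 Loops and spins

We use the standard loop representation [10]. The interfaces between open and dual clusters form $2L$ strands, with site $i$ between strands $2i-1$ and $2i$. Each bond acts on two neighbouring strands as the identity or as a Temperley–Lieb generator $e_i$. Configurations are therefore the diagrams in the expansion of

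$$\Big[\prod_{i\ \rm odd}(1+e_i)\prod_{i\ \rm even}(1+e_i)\Big]^M,\tag{3}$$

where $e_{2L}$ occurs only for PBC.

Let $D$ be the number of strands joining the two ends. These strands separate spanning open clusters from spanning dual ones. So at least $k$ clusters span exactly when $D\ge2k$, except for PBC with $k=1$. In that case, an open or a dual cluster spans exactly when there is no non-contractible loop. By self-duality this event has probability between $P$ and $2P$.

Put $k'=0$ in this exceptional case and $k'=k$ otherwise. Give contractible loops weight $2\cos\gamma$ and non-contractible loops weight $2\cos\pi t$, with $t=0$ unless $k'=0$. Let $\mathcal Z_M$ be the total weight of diagrams with $D\ge2k'$, and let $\Lambda=\lim\mathcal Z_M^{1/M}$. Then

$$\epsilon_k(L)=L\ln(2^{-N_b}\Lambda),\qquad N_b=2L\ \text{(PBC)},\quad N_b=2L-1\ \text{(FBC)},\tag{4}$$

at $\gamma=\pi/3$, with $t=1/2$ in the exceptional case.

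Now put a spin $\sigma_i=\pm1$ on each strand and call down spins particles. Let $q=e^{i\gamma}$ and $c=2\cos(\gamma/2)$. The gate $R_i$ is the identity on parallel spins $i,i+1$, and is $\left(\begin{smallmatrix}c&1\\1&c\end{smallmatrix}\right)$ on $\uparrow\downarrow,\downarrow\uparrow$. Set $U=\prod_{\rm odd}R_i\prod_{\rm even}R_i$, with these boundary rules:

- For PBC, a hop between strands $2L$ and $1$ carries a phase $e^{\pm2\pi it}$, according to its direction.
- For FBC, in the even layer a particle on strand $1$ gets the factor $q^{-1/2}$, and one on strand $2L$ gets $q^{1/2}$.

**Lemma 1.** *(a) $\Lambda$ is real-analytic for $0<\gamma<\pi/2$, $|t|<1/2$. At $\gamma=\pi/3$ it is continuous as $t\uparrow1/2$.*

*(b) For $\pi/3\le\gamma<\pi/2$ and $|t|$ small in terms of $L$, $\Lambda$ is the spectral radius of $U$ in the sector with $m=L-k'$ particles.*

*Proof.* (a) Let one double layer act on the link patterns with $2k'$ unpaired strands, discarding terms that join two unpaired strands. This is a finite nonnegative matrix. It is irreducible, since the $e_i$ carry any pattern to any other.

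A diagram acts nontrivially on some pattern exactly when $D\ge2k'$, and attaching the pattern adds at most $L$ loops. So $\Lambda$ is the Perron–Frobenius eigenvalue, which is analytic.

For $\gamma=\pi/3$ and $0\le2\cos\pi t\le1$, $\mathcal Z_M$ is submultiplicative. Thus $\Lambda=\inf_M\mathcal Z_M^{1/M}$ is upper semicontinuous and nondecreasing in $\cos\pi t$. This gives the continuity.

(b) Represent $e_i$ by $\left(\begin{smallmatrix}q&1\\1&q^{-1}\end{smallmatrix}\right)$ on antiparallel spins and by $0$ on parallel ones. Then $1+e_i=\Gamma_iR_i\Gamma_i$ with $\Gamma_i=q^{(\sigma_i-\sigma_{i+1})/8}$, so (3) is conjugate to $U^M$.

In our sector the entries of a diagram are bounded by its loop weight, and vanish unless $D\ge2k'$. At $t=0$ their sum is the loop weight times $c^{2L-D}\binom D{D/2-k'}\ge1$. Indeed, each arc contributes $q^{1/2}+q^{-1/2}$, and each oriented through-strand contributes $1$.

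For $k'=0$ the net winding of the oriented open strands is bounded in terms of $L$. So the real part of this sum remains comparable to the loop weight for small $t$. Hence $\|U^M\|$ and $\mathcal Z_M$ grow at the same rate. ∎

### 3.2 Bethe vectors

The eigenvectors are due to Baxter [11] and Owczarek and Baxter [12]. We recall the verification. A gate maps the one-particle amplitudes

$$(\alpha_l,\alpha_r)=\big(\sinh(\lambda-\tfrac{i\gamma}4),-\sinh(\lambda+\tfrac{i\gamma}4)\big)\quad\text{to}\quad(\alpha'_l,\alpha'_r)=\big(\sinh(\lambda-\tfrac{3i\gamma}4),-\sinh(\lambda+\tfrac{3i\gamma}4)\big).$$

Define $\phi_a(\lambda)=\frac1\pi\arctan(\tanh\lambda\cot a)$, $p=\phi_{\gamma/4}+\phi_{3\gamma/4}$ and $\vartheta=\phi_\gamma$. Then $\alpha_l\alpha_l'/(\alpha_r\alpha_r')=e^{2\pi ip}$. Let $f_\lambda$ be the wave equal to $e^{-2\pi ipj}(\alpha_l,\alpha_r)$ on strands $(2j,2j+1)$. It enters every gate proportionally to $(\alpha_l,\alpha_r)$, and a double layer multiplies it by

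$$\mu(\lambda)=\frac{\alpha_l'\alpha_r'}{\alpha_l\alpha_r}=\frac{\cosh2\lambda-\cos(3\gamma/2)}{\cosh2\lambda-\cos(\gamma/2)}.$$

For PBC, let $\Phi(i_1<\dots<i_m)$ be the antisymmetrization in $\lambda_1,\dots,\lambda_m$ of

$$\prod_{j<l}\sinh(\lambda_l-\lambda_j-i\gamma)\prod_jf_{\lambda_j}(i_j).$$

For FBC, include the factor $\prod_je^{-\lambda_j}\prod_{j<l}\sinh(\lambda_l+\lambda_j-i\gamma)$ and antisymmetrize over sign changes as well.

When two particles share a gate, independent evolution differs from the true one by

$$\alpha'_l(\lambda_1)\alpha'_r(\lambda_2)-\alpha_l(\lambda_1)\alpha_r(\lambda_2)=-i\sin\tfrac\gamma2\,\sinh(\lambda_1-\lambda_2-i\gamma).$$

This cancels on antisymmetrization. At the free ends the discrepancies are $\alpha_r'-q^{-1/2}\alpha_r$ and $\alpha_l'-q^{1/2}\alpha_l$, both constant multiples of $e^\lambda$. The first cancels under $\lambda_1\to-\lambda_1$.

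Cancellation of the second, or twisted periodicity for PBC, is ensured by the Bethe equations. Regard all functions as functions of $\theta=\pi\lambda/\gamma$. The equations we need, for real roots $\theta_1<\dots<\theta_N$, are

$$Z(\theta_j)=j-\frac{N+1}2-t,\qquad Z(\theta)=Z_b(\theta)-\sum_{l=1}^N\vartheta(\theta-\theta_l).\tag{5}$$

For PBC, $N=m$ and $Z_b=Lp$. For FBC the roots correspond to $0,\pm\lambda_1,\dots,\pm\lambda_m$, so $N=2m+1$, and $Z_b=2Lp+\vartheta(\theta)+\vartheta(2\theta)$. If (5) holds, then $U\Phi=\prod_{j=1}^m\mu(\lambda_j)\,\Phi$.

At $(\gamma,t)=(\pi/2,0)$ we have $\vartheta=0$ and $c^2-1=1$, so $U$ is an $m$-th exterior power. The one-particle eigenvalues are $\mu^{\pm1}$, with $\mu+\mu^{-1}=4+2\cos2\pi p$. For PBC, $p$ is taken modulo $1$ and $Lp\in\mathbb Z+\frac{m-1}2$. For FBC, $2Lp=1,\dots,L-1$, and there are two further eigenvalues $1$.

Equation (5) selects the $m$ largest eigenvalues, which strictly exceed the rest, and $\Phi$ is a nonzero Slater determinant. So near $(\pi/2,0)$, $\Phi$ belongs to a simple dominant eigenvalue. By Lemma 1(b), near this point and for $\gamma<\pi/2$,

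$$\Lambda=\prod_{j=1}^m\mu(\lambda_j).\tag{6}$$

## 4. Bethe roots

### 4.1 The counting function

We use the counting function of [14] and, as in [13], continue from the free-fermion point. Let $\pi/3\le\gamma\le\pi/2$. In the variable conjugate to $\lambda$, $d\phi_a$ has Fourier transform $\sinh((\frac\pi2-a)\omega)/\sinh\frac{\pi\omega}2$. The kernel $K=d\vartheta/d\theta$ is even, nonnegative, nonincreasing in $|\theta|$ and positive definite. It satisfies

$$\textstyle\int K=1-\frac{2\gamma}\pi\le\frac13,\qquad K(0)=\frac{\gamma\cot\gamma}{\pi^2}\le\frac1{16}.$$

Let $z_0$ be the odd solution of $z_0+K*z_0=Z_b$, and for $a>0$ put $z_a(\theta)=\frac a\pi\arctan(\sqrt2\sinh\theta)$. Fourier transformation gives $z_0=z_L$ for PBC. For FBC it gives $z_0=z_{2L}+\zeta$, where $d\zeta$ has transform

$$\frac{\sinh((\pi-2\gamma)\omega/4)}{\sinh((\pi-\gamma)\omega/4)}\cdot\frac{\cosh(\gamma\omega/4)}{\cosh(\gamma\omega/2)}.$$

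Both factors are transforms of nonnegative functions. Hence $\zeta'\ge0$ and $\zeta_\infty:=\zeta(\infty)\le\frac14$. Set $\zeta_\infty=0$ for PBC.

Let $h=z_0(\infty)-|z_0|$. With $\alpha=\frac\pi2-\frac\pi a|z_a|$ we have $z_a'=\frac a\pi\sin\alpha\sqrt{1+\sin^2\alpha}$. Therefore

$$z_0'\ge\tfrac2\pi(h-\zeta_\infty).\tag{7}$$

For a solution of (5), define

$$n=\tfrac12\sum_j\operatorname{sgn}(\theta-\theta_j)-\frac t{1+\int K},\qquad u=n-z_0,\qquad z=z_0-K*u,\qquad s=n-z.$$

Then $s=\frac12\sum_j\operatorname{sgn}(\theta-\theta_j)-Z-t$. So (5) says that **$s$ jumps from $-\frac12$ to $\frac12$ at every root**.

Write $u(\pm\infty)=\mp\nu_\pm/2$. For FBC, $\nu_\pm=2k-1+2\zeta_\infty$. For PBC, $\nu_\pm=k'\pm2t/(1+\int K)$. In all cases $|\nu_+|=|\nu_-|$, and at the percolation point this is the $\nu$ of Table 1.

At $\gamma=\pi/3$, inverting $s=u+K*u$ gives

$$u=s-G*s,\qquad z=z_0-G*s,\qquad G(\theta)=\frac\theta{2\pi^2\sinh\theta},\qquad\int e^{\sigma\theta}G=\frac1{4\cos^2(\pi\sigma/2)}.\tag{8}$$

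Call a solution *regular* if:

- $z'>0$ at every root;
- $s\le\frac12$ at every point with a root to its left;
- $s\ge-\frac12$ at every point with a root to its right.

**Lemma 2.** *Let $V=\max(|\nu_+|/2,3/4)$ and $h_*=V/5+\zeta_\infty$.*

*(a) $|u|\le V$, $|z-z_0|\le V/3$ and $|z'-z_0'|\le V/8$. Also $z'>0$ wherever $h\ge h_*$.*

*(b) If $\nu_+\ge0$, then $s<\frac12$ on the right tail $\{h<h_*\}$, and this tail contains no root. The reflected statement holds if $\nu_-\ge0$. If both hold, the solution is regular.*

*(c) Let $\gamma=\pi/3$ and $0\le\nu_+\le\frac34$, and suppose $s\ge-\frac12$ to the left of the last root. Then $s>-\frac12$ to the right of it.*

*Proof.* (a) The function $u$ decreases between roots, and its one-sided limits at a root are $\pm\frac12-K*u$. Thus $\|u\|_\infty\le\max(|\nu_+|/2,\frac12+\frac13\|u\|_\infty)$, which gives $|u|\le V$. The rest follows from $\|K\|_1\le\frac13$, $\|K'\|_1\le\frac18$, (7) and $\frac2{5\pi}>\frac18$.

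(b) We have $h_*+V/3\le(\nu_++1)/2$. So on the tail $z>z_0(\infty)-(\nu_++1)/2=n(\infty)-\frac12$, that is, $s<\frac12$. If both tails are covered, all roots lie in an interval on which $z'>0$, and regularity follows.

(c) Beyond the last root, (8) gives $s=-\nu_+/2+z_0(\infty)-z_0+G*s>-\frac38+\frac14\inf s$. This forces $\inf s\ge-\frac12$, and then the claim follows. ∎

**Proposition 3.** *At the percolation point, (5) has a regular solution for which (6) holds. It is symmetric if $t=0$.*

*Proof.* The Jacobian of (5) is $z'(\theta_j)\delta_{jl}+K(\theta_j-\theta_l)$. It is positive definite at a regular solution.

For $t=0$, every solution is regular and its roots are bounded, by Lemma 2(b). Roots cannot collide, because the values $Z(\theta_j)$ are distinct. So the solution at $\gamma=\pi/2$ continues analytically to $\gamma=\pi/3$, and it stays symmetric by local uniqueness. Equation (6) persists by Lemma 1(a).

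In the exceptional case we must also move $t$ from $0$ to $\frac12$. Now $\nu_-=-3t/2$ is negative, and we control the left tail by a symmetry. Put

$$\mathcal A_t(\theta)=4\cos^2(\pi s(\theta))\prod_j\frac{|\sinh(\lambda-\lambda_j+i\gamma)|^2}{\sinh^2(\lambda-\lambda_j)}.$$

This function is real-analytic and tends to $4\cos^2\pi t$ at $\pm\infty$. It vanishes at a root exactly when $z'=0$ there. Elsewhere it vanishes exactly when $s\in\mathbb Z+\frac12$.

We use the following result of [11]. Up to the signs $(-1)^{i_1+\dots+i_m}$, $\Phi$ is an eigenvector of the six-vertex row transfer matrix with alternating column rapidities $\pm i\gamma/4$ and twist $t$. In a normalization independent of $t$, its eigenvalue at real spectral parameter $\lambda$ has squared modulus $\mathcal A_t$.

Reversing all spins changes $t$ to $-t$, both in that matrix and in $U$. Near $(\pi/2,0)$ it therefore exchanges the two dominant vectors, so $\mathcal A_{-t}=\mathcal A_t$. Reflecting the roots gives $\mathcal A_{-t}(\theta)=\mathcal A_t(-\theta)$. By analyticity, $\mathcal A_t$ is even along the whole branch.

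Consider the property that $|s|\le\frac12$ and $\mathcal A_t$ has no real zero. It implies regularity. It holds at $t=0$ by Lemma 2(b,c), and it is open for $t<\frac12$.

It is also closed. The roots are bounded above by Lemma 2(b). If the lowest $j$ roots escaped to $-\infty$, the sum of their equations would give $t=2j/3>\frac12$. So a subsequential limit is a solution with $|s|\le\frac12$ and even $\mathcal A_t$. For $\theta\ge0$, $\mathcal A_t$ has no zero: where $h\ge h_*$ use $z'>0$, and on the tail use Lemma 2(b,c). Evenness covers $\theta\le0$.

Thus the branch reaches $t=\frac12$, and Lemma 1(a) gives (6). ∎

### 4.2 An exact identity

From now on $\gamma=\pi/3$. Then $\zeta'=1/(2\pi\cosh\theta)$, so

$$z_0'=z_\ell'\ \ \text{(PBC)},\qquad z_0'=z_\ell'-\frac1{2\pi\cosh\theta\cosh2\theta}\ \ \text{(FBC)}.\tag{9}$$

This is the origin of $\ell$ in Table 1.

Let $\omega$ now be conjugate to $\theta$, and put $v=\pi\omega/2$. The transform of $\ln\mu$ is $4\pi\sinh2v\,\sinh(v/2)/(\omega\sinh3v)$. Since $\int_{\mathbb R}\frac{\sinh^2v}{v\sinh3v}dv=\ln2$, we obtain

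$$\int\ln\mu\,dz_a=a\ln4,\qquad\int\ln\mu\,d\zeta-\ln\mu(0)=-\ln4,\qquad(\ln\mu-G*\ln\mu)'=-\frac{2\pi}\ell z_\ell'\tanh\theta.$$

By (6), $\ln\Lambda$ equals $\int\ln\mu\,dn$ for PBC and $\frac12[\int\ln\mu\,dn-\ln\mu(0)]$ for FBC. Insert $n=z_0+s-G*s$. The terms independent of $s$ add up to $N_b\ln2$. So in all cases (4) becomes

$$X=-\int\tanh\theta\;z_\ell'\,s\,d\theta.\tag{10}$$

The next step is a finite-lattice form of the dilogarithm trick of [14]. The function $s^2$ is continuous at the roots, so $z's=-\frac12(s^2)'$. Also $z_0'=z'+G'*s$. Hence, for smooth $w$ with exponentially decaying $w'$,

$$-\int wz_0's=\frac38\big[ws^2\big]_{-\infty}^{\infty}-\frac12\int w's^2-\frac12\iint\big(w(\theta)-w(\theta')\big)G'(\theta-\theta')s(\theta)s(\theta').\tag{11}$$

To check the boundary term, integrate over $|\theta|<R$. Integration by parts gives $\frac12[ws^2]$. The part $|\theta'|<R$ of the convolution is symmetrized using the oddness of $G'$. The part $|\theta'|>R$ tends to $-[ws^2]\int_0^\infty G=-\frac18[ws^2]$.

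Take $w=\tanh\theta$, use $s(\pm\infty)=\mp\frac23\nu_\pm$, and set $H(\theta)=\theta\coth\theta-1$. This gives

$$-\int\tanh\theta\,z_0's=x-\frac12\int\frac{s^2-\frac1{12}}{\cosh^2\theta}+\frac1{4\pi^2}\iint\frac{H(\theta-\theta')\,s(\theta)s(\theta')}{\cosh\theta\cosh\theta'}.\tag{12}$$

Cardy's value $x$ thus appears exactly at finite $L$. It remains to evaluate the two integrals.

## 5. The extreme roots

### 5.1 Cancellation in the bulk

Put $b=\ln(L/k)$ and $\rho(\theta)=\min(1,e^{8(|\theta|-b)})$. We write $f=\mathcal O(W)$ if $f$ and each of its derivatives are bounded by constant multiples of $W$. Here $W$ is a weight that varies by a bounded factor on unit intervals.

**Lemma 4.** *If $f=\mathcal O(W)$, then*

$$\Big|\int fs\Big|\le Ck\int W\rho,\qquad\Big|\int f\,(s^2-\tfrac1{12})\Big|\le Ck^2\int W\rho.$$

*The first bound may be applied in each variable of a double integral.*

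*Proof.* By a smooth partition of unity, assume $f$ is supported in an interval of length $2$. Since $|s|\le Ck$, only the region $|\theta|\le b-C$ needs an argument.

This region lies between the extreme roots, because $h\le2V$ outside them. On it $z'\asymp Le^{-|\theta|}$. The higher derivatives of $z$ are $O(Le^{-|\theta|})$, since those of $K*u$ are $O(k)$.

On this region $s$ and $s^2-\frac1{12}$ are periodic functions of $z$ with mean zero. Eight integrations by parts gain a factor $(Le^{-|\theta|})^{-8}\le\rho$. ∎

### 5.2 The edge problem

Let $B=\ln(\sqrt2\,\ell/\pi)$ and $\xi=\theta-B$. By (9), for $\theta\ge0$,

$$z_0(\theta)-z_0(\infty)=-e^{-\xi}+O(Le^{-3\theta}).\tag{13}$$

In the *edge problem* we take $z_0=-e^{-\xi}$, $h=e^{-\xi}$ and $\zeta_\infty=0$. The roots are $\xi_0>\xi_1>\cdots$, and $n(\xi)=-\nu/2-\#\{j:\xi_j>\xi\}$. We require that $u$ be bounded and that $s$ jump from $-\frac12$ to $\frac12$ at each root. Lemmas 2 and 4 hold with the same proofs, with $\theta$ in place of $|\theta|$ in $\rho$. In this subsection and the next, $\nu$ may be negative.

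We solve this problem by the correspondence of [15] between Bethe equations and differential equations. For $\nu>-1$, put $g=\nu^2-\frac14$ and consider

$$-\varphi''+(y+g/y^2)\varphi=E\varphi,\qquad y>0.\tag{14}$$

We use the following standard facts from Sturm–Liouville and turning point theory [16]. There are solutions $\varphi_\nu=y^{\nu+1/2}(1+O(y^2))$ at $0$ and $\varphi_\infty\sim\operatorname{Ai}(y-E)$ at infinity in $|\arg y|<\pi$. Their Wronskian $Q(E)$ is entire of order at most $3/2$ and continuous in $\nu$. Its zeros are the simple eigenvalues $0<E_0<E_1<\cdots$. Matching $\sqrt yJ_\nu(\sqrt Ey)$ with $\operatorname{Ai}(y-E)$ at $y=1$ and counting nodes gives

$$\tfrac2{3\pi}E_j^{3/2}=j+\tfrac{1+\nu}2+o(1).\tag{15}$$

**Lemma 5.** *For $\nu\ge0$ and for $\nu=-\frac34$, the points given by $e^{-\xi_j}=\frac2{3\pi}E_j^{3/2}$ form a regular solution of the edge problem.*

*Proof.* Let $\Omega=e^{2\pi i/3}$. The functions $\Omega^{\pm1}\varphi_\infty(\Omega^{\pm1}y,\Omega^{\pm1}E)$ solve (14). As for the Airy function, their sum has zero Wronskian with $\varphi_\infty$. So the sum equals $-T(E)\varphi_\infty$, where $T$ depends only on $g$ and equals $1$ for $g=0$. Taking the Wronskian with $\varphi_\nu$ gives

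$$T(E)Q(E)=\Omega^{-\nu}Q(\Omega E)+\Omega^{\nu}Q(\Omega^{-1}E).\tag{16}$$

Define $n,u,z,s$ from the $\xi_j$, for any $\nu>-1$. By (15), $u$ is bounded and approaches a mean-zero sawtooth in $e^{-\xi}$ as $\xi\to-\infty$. So $K*u\to0$ there, and

$$m_j:=z(\xi_j)+j+\tfrac{1+\nu}2\longrightarrow0.$$

We must show that every $m_j$ vanishes. Let $e^{-\xi}=\frac2{3\pi}E^{3/2}$. Then

$$K*u=-\frac\nu6+\int\Big(\vartheta(\xi-\xi')-\frac16\Big)\big(dn-e^{-\xi'}d\xi'\big),\qquad\vartheta(\xi-\xi_j)-\frac16=\frac1\pi\arg\Big(1-\frac{\Omega E}{E_j}\Big).$$

Cut the integral at $\xi'=-R$ and let $R\to\infty$, working modulo multiples of $E$. By Hadamard's theorem the $dn$ part tends to $\frac1\pi\arg Q(\Omega E)$, with the argument normalized to vanish at $E=0$. The other part tends to $-e^{-\xi}$, because

$$\int(\vartheta-\tfrac16)e^{\sigma\theta}d\theta=-\frac1{\sigma(1+2\cos\pi\sigma)}$$

continues to the value $1$ at $\sigma=1$. The pole passed at $\sigma=\frac23$ corresponds to the multiple of $E$. So for some constant $\kappa$,

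$$z=\frac\nu6-\frac1\pi\arg Q(\Omega E)+\kappa E.$$

At $E=E_j$, (16) gives $m_j-\kappa E_j\in\mathbb Z$. Since $m_j\to0$, $E_j\to\infty$ and $E_{j+1}-E_j\to0$, we get $\kappa=0$. Hence each $m_j$ is an integer, independent of $\nu$ by continuity. Moreover,

$$|T(E)Q(E)|=2|Q(\Omega E)|\,|\cos\pi(z+\nu/2)|.\tag{17}$$

For $\nu=\frac12$ we have $T=1$. So $z+\nu/2$ is a half-integer only at the roots, and it tends to $\frac13$ at $+\infty$. This forces $0\le m_0\le m_1\le\cdots$, so all $m_j$ vanish.

For $\nu\ge0$, regularity follows from Lemma 2(b). For $\nu=\frac34$, Lemma 2(a–c) and (17) show that $T$ has no positive zero. The same $T$ serves for $\nu=-\frac34$. In that case (17) shows that $s\notin\mathbb Z+\frac12$ off the roots and that $z'\ne0$ at the roots. Between consecutive roots $s$ runs from $\frac12$ to $-\frac12$, so $|s|<\frac12$ there. Hence $z'>0$ at all roots, and $|s|<\frac12$ beyond $\xi_0$ as well. ∎

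Denote by $s_\nu$ the function $s$ of this solution.

### 5.3 Three moments

Let $J_\nu(\sigma)=-\int e^{-\sigma\xi}s_\nu\,d\xi$; from here on $J$ denotes this transform. Such integrals are summed over a smooth partition of unity. By Lemma 4, $J_\nu$ is analytic for $0<\operatorname{Re}\sigma<8$ and grows at most polynomially on vertical lines.

**Lemma 6.** *For $\nu\ge\frac34$ and for $\nu=-\frac34$,*

$$J_\nu(1)=\frac g6,\qquad J_\nu'(1)=\frac g6\Big[\psi(\nu+\tfrac12)+\frac32-\ln12\pi\Big]-\frac5{72},\qquad J_\nu(3)=\frac{35\,g(g-1)}{432\pi^2}.$$

*Proof.* We expand $\Theta(\beta)=\sum_j\exp(-\beta^{2/3}E_j)$ as $\beta\to0$ in two ways.

*First expansion.* We have $\Theta=\int F(\xi-a)\,dn$, with $F(\xi)=\exp(-e^{-2\xi/3})$ and $e^a=3\pi\beta/2$. Insert $n=-e^{-\xi}+s_\nu-G*s_\nu$ and use $\int e^{\sigma\xi}F'=\Gamma(1-\frac{3\sigma}2)$. This gives

$$\Theta=\frac1{2\sqrt\pi\beta}-\frac\nu2+\frac1{2\pi i}\int_{\operatorname{Re}\sigma=1/2}\Big(1-\frac1{4\cos^2\frac{\pi\sigma}2}\Big)Y(\sigma)\,d\sigma,\qquad Y=\Gamma(1-\tfrac{3\sigma}2)\Big(\frac{3\pi\beta}2\Big)^\sigma J_\nu(\sigma).$$

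Move the contour to $\operatorname{Re}\sigma=\frac72$. The poles at $\frac23,\frac43,\frac83,\frac{10}3$ cancel. The pole at $2$ gives a multiple of $\beta^2$. The double poles at $1$ and $3$ give $\pi^{-2}[Y'(1)+Y'(3)]$. So the terms of orders $\beta\ln\beta$, $\beta$ and $\beta^3\ln\beta$ in $2\sqrt\pi\,\Theta$ are

$$-6\beta\Big[J_\nu'(1)+J_\nu(1)\Big(\ln\frac{3\pi\beta}2-\frac32\psi(-\tfrac12)\Big)\Big]+\frac{36\pi^2}{35}J_\nu(3)\,\beta^3\ln\beta.\tag{18}$$

*Second expansion.* By scaling, $\Theta=\operatorname{Tr}\exp(\partial_y^2-g/y^2-\beta y)$. The Feynman–Kac formula gives $\Theta=\int e^{-\beta A}d\mathbf m$. Here $\mathbf m$ is the measure on Bessel loops of duration one, and $A$ is the mean position of the loop. At every time, the position has density $p_\nu(y)=\frac y2e^{-y^2/2}I_\nu(y^2/2)$.

Loops that hit $0$ occur only for $\nu=-\frac34$. Their position density $p_{-3/4}-p_{3/4}$ is integrable with a Gaussian tail, so they contribute an entire function of $\beta$.

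The other loops have the form $A+W>0$ and carry the measure

$$\frac{dA}{2\sqrt\pi}\,\mathbb P(dW)\exp\Big(-g\int_0^1(A+W)^{-2}\Big).$$

Here $W$ is a Brownian bridge minus its mean, with $\mathbb E\int W^2=\frac16$. Since $g>0$, Taylor expansion shows that $A$ has density

$$\frac1{2\sqrt\pi}\Big[1-\frac g{A^2}+\frac{g(g-1)}{2A^4}+O(A^{-5})\Big].$$

Consequently

$$2\sqrt\pi\,\Theta=\beta^{-1}+c_0-g\beta\ln\beta+c_1\beta+c_2\beta^2+\frac{g(g-1)}{12}\beta^3\ln\beta+O(\beta^3).\tag{19}$$

To find $c_1$, compare with $\Theta_0=\int e^{-\beta y}p_\nu\,dy=\int d\mathbf m\,e^{-\beta A}\int_0^1e^{-\beta W}$. Since $\int_0^1W=0$, we have $2\sqrt\pi(\Theta_0-\Theta)=\beta/12+o(\beta)$. The classical Mellin transform of $e^{-y}I_\nu(y)$ gives

$$\int_0^\infty y^\sigma\big(2\sqrt\pi\,p_\nu-1\big)dy=\frac{\Gamma(\nu+1+\frac\sigma2)\,\Gamma(-\frac{1+\sigma}2)}{2\,\Gamma(\nu-\frac\sigma2)},\qquad-\tfrac12<\operatorname{Re}\sigma<1.$$

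Near $\sigma=1$ this is $g/(\sigma-1)+g\psi(\nu+\frac12)-\frac g2\psi(2)-\frac12+o(1)$. Multiply by $\Gamma(-\sigma)\beta^\sigma$ and take minus the residue at $1$. After subtracting $\beta/12$ we obtain

$$c_1=-g\psi(\nu+\tfrac12)+\tfrac32g\psi(2)+\tfrac5{12}.$$

Now compare (18) with (19), using $\psi(-\frac12)-\psi(2)=1-2\ln2$. ∎

### 5.4 Comparison with the finite system

**Lemma 7.** *If $b\ge C$, then for every unit interval $I\subset[b/2+2,\infty)$,*

$$\int_I|s(\theta)-s_{\nu_+}(\theta-B)|\,d\theta\le Cke^{-b/6}.$$

*The same holds for $-s(-\theta)$ and $s_{\nu_-}$.*

*Proof.* Subtract $z_0(\infty)$ from the functions $n,z,z_0$ of the finite system. Mark the edge solution with a tilde, and write $\delta$ for the difference. Both step functions end at $-\nu_+/2$, so $\delta n$ is integer valued.

Let $\chi$ be a smooth cutoff rising from $0$ to $1$ on $[b/2-1,b/2+1]$. On its support, $\delta n\,\delta z\ge0$. Indeed, if $n>\tilde n$, regularity gives $z\ge n-\frac12\ge\tilde n+\frac12\ge\tilde z$. The other case is symmetric.

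The function $f=\chi\,\delta n$ has compact support, and $|f|\le Ck$ by Lemma 2 and (13). We have

$$\delta z=-K*f+\mathcal R,\qquad\mathcal R=\delta z_0+K*(\chi\,\delta z_0)-K*((1-\chi)\delta u).$$

On the support of $\chi$,

$$|\mathcal R(\theta)|\le Cke^{-b/3}e^{-2(\theta-b/2)/3}.$$

For the first two terms this follows from (13) and $K=\mathcal O(e^{-2|\theta|/3})$. For the third, write $u=s-G*s$ for each solution. Then apply Lemma 4 in the integration variable $\theta'$, with weight $e^{-2(\theta-b/2)/3}e^{-2|\theta'-b/2|/3}$.

Since $\int f\,\delta z\ge0$, we get $\int f\,K*f\le\int f\mathcal R\le Ck^2e^{-b/3}$. Positive definiteness gives $|K*f|^2\le K(0)\int f\,K*f$. Hence $|\delta z|\le Cke^{-b/6}$ for $\theta\ge b/2$.

Within distance $1/C$ of every edge root, $\tilde z'\ge e^{-\xi}/C\ge k/C^2$. For $\nu\ge0$ this follows from Lemma 2. For $\nu=-\frac34$, Lemma 2 covers all but finitely many roots, and regularity covers the rest.

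So $z$ crosses the level $\tilde z(\xi_j)$ within distance $Cke^{-b/6}e^{\xi_j}$ of $\xi_j$. By regularity, the corresponding root of the finite system lies within this distance too. A unit interval near $\xi$ contains $O(e^{-\xi})$ edge roots. Thus $\int_I|\delta n|\le Cke^{-b/6}$, and $\delta s=\delta n-\delta z$ gives the claim. Reflection gives the second statement. ∎

## 6. Finite size corrections

*Proof of Theorem 1.* If $b$ is bounded, every term of (2) is $O(k^2)$, by (10) and $\Psi=\ln k+O(1)$. There is then nothing to prove, so let $b$ be large.

By (9) and Lemma 4, the left side of (12) is $X+O(ke^{-3b})$. On the right side, split each variable by smooth cutoffs to $\theta\ge-1$ and $\theta\le1$, and reflect the second piece. Then make three changes.

1. Replace $1/\cosh\theta$ by $2e^{-\theta}$. In the mixed terms, replace $H(\theta+\theta')$ by $\theta+\theta'-1$. By Lemma 4 the error is $O(k^2be^{-4b})$.

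2. Replace $s(\theta)$ and $-s(-\theta)$ by $s_{\nu_\pm}(\theta-B)$. By Lemmas 4 and 7, the differences, and the differences of the squares, obey the bounds of Lemma 4 with $\rho$ replaced by $\min(\rho,e^{-b/6})\le e^{-b/12}\rho^{1/2}$. The error is $O(k^2be^{-2b-b/12})$.

3. Remove the cutoffs. The error is $O(k^2be^{-8b})$.

All these errors are $O(k^2e^{-2b-b/13})$, which is the error term of (2).

To evaluate the terms involving a single edge, apply (11) to $s_\nu$ with $w=e^{-2\xi}$. This is done piece by piece in a partition of unity. Each piece has $\int w'=0$, and Lemma 4 justifies the sum. We find

$$J_\nu(3)=\int e^{-2\xi}\big(s_\nu^2-\tfrac1{12}\big)-\frac1{2\pi^2}\iint H(\xi-\xi')e^{-\xi-\xi'}s_\nu(\xi)s_\nu(\xi').$$

So each edge contributes $-2e^{-2B}J_{\nu_\pm}(3)$ to (12). The two mixed terms contribute

$$-\frac2{\pi^2}e^{-2B}\iint(2B-1+\xi+\xi')\,e^{-\xi-\xi'}s_{\nu_+}(\xi)s_{\nu_-}(\xi').$$

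Now $e^{-2B}=\pi^2/(2\ell^2)$, $g=3x$ and $J_{\nu_\pm}(1)=x/2$. Up to the stated error, Lemma 6 gives

$$\begin{aligned}\ell^2(X-x)&=-2\pi^2J_{\nu_+}(3)-(2B-1)\frac{x^2}4+\frac x2\big[J'_{\nu_+}(1)+J'_{\nu_-}(1)\big]\\&=-\frac{35}{24}x^2+\frac{35}{72}x+\frac{x^2}2\big[\Psi+2-B-\ln12\pi\big]-\frac5{72}x.\end{aligned}$$

Since $B+\ln12\pi=\ln(12\sqrt2\,\ell)$, this is (2). ∎

## 7. Free boundaries

For fixed $k$, Theorem 1 gives

$$\epsilon_k(L)=\epsilon_k+\frac{|\epsilon_k|L_0}{L+L_0}+\frac{\epsilon_k^2}{4\pi}\frac{\ln L}{L^2}+O(L^{-2}),\qquad L_0=\frac1{2\sqrt2}.\tag{20}$$

For bond percolation, the fitting form $A/(L+L_0)$ of [3] is thus correct to first order. The shift $L_0$ is the same for every $k$, and $A=|\epsilon_k|L_0$. No correction of order $L^{-0.85}$, the alternative examined in [3], is present.

## 8. Periodic boundary conditions

On the cylinder the $1/L$ term is absent. The leading correction at fixed $k$ is the same logarithmic term as in (20), so a pure $1/L^2$ law fails for every $k$. For $k=1$ we have $\Psi=4-\gamma_E-3\ln2$, where $\gamma_E$ is Euler's constant. Hence

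$$X=\frac5{48}+\frac{25}{4608\,L^2}\Big[\frac{133}{12}-\gamma_E-\ln(96\sqrt2\,L)\Big]+O(L^{-2-1/13}).\tag{21}$$

*Proof of Theorem 2.* Let $k\ge2$. The solution is symmetric, so $s/\cosh\theta$ is odd and has integral zero. Each term of the series

$$H(\theta)=\sum_{j\ge1}\Big(2-\frac{2\pi^2j^2}{\theta^2+\pi^2j^2}\Big)$$

is a constant minus a positive definite function. The double integral in (12) is therefore nonpositive.

On the right tail $h<k/10$, Lemma 2 gives $s\le-\frac k2+\frac k{10}+\frac k6<-\frac k5$. This tail contains $[b+C,\infty)$. So (10) and (12) give

$$X\le\frac{k^2}3-\frac12\int\frac{s^2}{\cosh^2\theta}\le\frac{k^2}3-\frac{k^4}{CL^2}.\tag{22}$$

(a) The probability that $D\ge2k$ is submultiplicative in $M$. Thus $P(k,r;L)\ge e^{-2\pi Xr}$, and (22) gives the bound. The constant is optimal because $X/k^2\to\frac13$ when $k\to\infty$ and $k/L\to0$.

(b) For $k/L$ below a small absolute constant, Theorem 1 gives $x-X\asymp k^4L^{-2}\ln(L/k)$. In this range, that quantity tends to zero exactly when $k^4L^{-2}\ln L$ does. For larger $k/L$, (22) shows that $x-X\to\infty$. ∎

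## 9. Discussion

Table 2 compares (21), written as $X=\frac5{48}+(C_1+A_1\ln L)/L^2+\cdots$, with the published estimates of [8]. Those were extrapolated from widths $L\le15$.

**Table 2.** Correction amplitudes for one spanning cluster on the cylinder.

| | Exact | Estimate of [8] |
|---|---|---|
| $A_1$ | $-25/4608\approx-0.00543$ | $-0.0054(1)$ |
| $C_1$ | $\approx0.03036$ | $0.0306(1)$ |

The logarithmic amplitude agrees within the quoted error. The constant differs by less than one percent, which is about 2.4 times the quoted error.

The uniformity in $k$ shows how far the conformal prediction extends on the lattice. Its relative error vanishes for all $k=o(L)$. On the cylinder, its absolute error vanishes precisely for $k=o(L^{1/2}(\ln L)^{-1/4})$.

The proof uses the integrability of bond percolation. It does not cover square site percolation or the cubic lattice, which were simulated in [3]. The shift $L_0$ and the correction amplitudes are expected to depend on the model. We have not tried to optimize the exponent $1/13$ in (2).

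## References

1. M. Aizenman, Nucl. Phys. B **485** (1997) 551.
2. J. Cardy, J. Phys. A **31** (1998) L105.
3. L.N. Shchur, *Incipient Spanning Clusters in Square and Cubic Percolation*, arXiv preprint (June 1999).
4. S. Smirnov, W. Werner, Math. Res. Lett. **8** (2001) 729; G. Lawler, O. Schramm, W. Werner, Electron. J. Probab. **7** (2002) no. 2.
5. OpenAI, *Square-lattice FK interfaces and nested loops for $1\le q<4$*, preprint (2026), github.com/openai/math.
6. K.K. Kozlowski, *On condensation properties of Bethe roots associated with the XXZ chain*, arXiv:1508.05741.
7. H. Duminil-Copin, K.K. Kozlowski, D. Krachun, I. Manolescu, T. Tikhonovskaia, *On the six-vertex model's free energy*, arXiv:2012.11675.
8. X. Feng, Y. Deng, H.W.J. Blöte, *Percolation transitions in two dimensions*, arXiv:0901.1370.
9. S. Lukyanov, *Low energy effective Hamiltonian for the XXZ spin chain*, arXiv:cond-mat/9712314.
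10. R.J. Baxter, S.B. Kelland, F.Y. Wu, J. Phys. A **9** (1976) 397.
11. R.J. Baxter, Stud. Appl. Math. **50** (1971) 51.
12. A.L. Owczarek, R.J. Baxter, J. Phys. A **22** (1989) 1141.
13. C.N. Yang, C.P. Yang, Phys. Rev. **150** (1966) 321.
14. H.J. de Vega, F. Woynarovich, Nucl. Phys. B **251** (1985) 439; A. Klümper, M.T. Batchelor, P.A. Pearce, J. Phys. A **24** (1991) 3111; C. Destri, H.J. de Vega, Phys. Rev. Lett. **69** (1992) 2313.
15. P. Dorey, R. Tateo, J. Phys. A **32** (1999) L419; V.V. Bazhanov, S.L. Lukyanov, A.B. Zamolodchikov, J. Stat. Phys. **102** (2001) 567.
16. F.W.J. Olver, *Asymptotics and Special Functions* (Academic Press, New York, 1974).
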